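\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sg}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf Precise asymptotic behavior and Fowler solutions for fractional Hardy--H\'enon equations with an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
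\maketitle

\begin{abstract}
We consider positive solutions of
$$
(-\Delta)^\sg u=|x|^\al u^p\qquad\text{in } B_1\setminus\{0\}\subset\R^n,
$$
where $n\ge2$ and $\sg\in(0,1)$. We determine their behavior at a non-removable singularity for all $-2\sg<\al<2\sg$ and $\frac{n+\al}{n-2\sg}<p<\frac{n+2\sg}{n-2\sg}$, and also for the fractional Yamabe equation $\al=0$, $p=\frac{n+2\sg}{n-2\sg}$. If $p\ne\frac{n+2\sg+2\al}{n-2\sg}$, the solution is asymptotic to the explicit homogeneous solution. This removes the restrictions $\al\le0$ and $p\le\frac{n+2\sg+\al}{n-2\sg}$ from a theorem of Yang and Zou. If $p=\frac{n+2\sg+2\al}{n-2\sg}$, we prove that global singular solutions have profiles periodic in $\ln|x|$, we classify them by their Hamiltonian, and we show that each local singular solution equals one of them up to a factor $1+O(|x|)$. The main tool is a sign property of the symbol of the radial fractional Laplacian, which forces the linearized equation to have a two-dimensional space of solutions.
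\end{abstract}

\section{Introduction and Main Results}

Gidas and Spruck \cite{GS} considered positive solutions of
$$
-\Delta u=|x|^\al u^p\qquad\text{in } B_1\setminus\{0\}\subset\R^n,\quad n\ge3,
$$
for $-2<\al<2$ and $\frac{n+\al}{n-2}<p<\frac{n+2}{n-2}$. They showed that a singular solution is comparable to $|x|^{-(2+\al)/(p-1)}$, and that it is asymptotic to an explicit multiple of this power if $p\neq\frac{n+2+2\al}{n-2}$. At the excluded exponent, solutions may oscillate. For $\al=0$ and $p=\frac{n+2}{n-2}$, Caffarelli, Gidas and Spruck \cite{CGS} proved that a singular solution is asymptotic to a Fowler solution $|x|^{-(n-2)/2}\psi(-\ln|x|)$, where $\psi$ is a periodic solution of an ODE; see also \cite{KMPS}.

This paper concerns the fractional equation
\begin{equation}\label{eq}
(-\Delta)^\sg u=|x|^\al u^p\qquad\text{in } B_1\setminus\{0\}\subset\R^n,
\end{equation}
where $(-\Delta)^\sg u(x)=c_{n,\sg}\,P.V.\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2\sg}}dy$. Throughout, $n\ge2$ and $\sg\in(0,1)$. A positive solution in an open set is positive and $C^2$ in that set, is nonnegative in $\R^n$, and belongs to $\mathcal L_\sg(\R^n)=L^1(\R^n,(1+|x|)^{-n-2\sg}dx)$. The singularity at $0$ is removable if $u$ extends continuously to $0$. We write
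$$
a=\frac{n-2\sg}2,\qquad b=\frac{n+2\sg}2,\qquad \beta=\frac{2\sg+\al}{p-1},\qquad p_S(\al)=\frac{n+2\sg+2\al}{n-2\sg},
$$
so that $p=p_S(\al)$ exactly when $\beta=a$. We also set
$$
\Lambda(z)=2^{2\sg}\frac{\Gamma(\frac{b+z}2)\Gamma(\frac{b-z}2)}{\Gamma(\frac{a+z}2)\Gamma(\frac{a-z}2)},\qquad C_{p,\sg,\al}=\Lambda(a-\beta)^{\frac1{p-1}}.
$$

For the fractional Yamabe equation, that is, $\al=0$ and $p=p_S(0)$, Caffarelli, Jin, Sire and Xiong \cite{CJSX} proved that singular solutions are comparable to $|x|^{-a}$ and asymptotically radial. They left open whether such a solution is asymptotic to a global one. Li and Bao \cite{LB} obtained asymptotic symmetry for Hardy weights. Yang and Zou \cite{YZ} proved that singular solutions are comparable to $|x|^{-\beta}$ in the analogue of the Gidas--Spruck range,
\begin{equation}\label{range}
-2\sg<\al<2\sg,\qquad \frac{n+\al}{n-2\sg}<p<\frac{n+2\sg}{n-2\sg}.
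\end{equation}
Their main theorem \cite[Theorem 1.1]{YZ} gives $|x|^\beta u(x)\to C_{p,\sg,\al}$ under three further assumptions:
$$
\al\le0,\qquad p\le\frac{n+2\sg+\al}{n-2\sg},\qquad p\ne p_S(\al).
$$
Later, Chen and Zhou \cite{CZ} bounded the lower and upper limits of $|x|^\beta u$ in terms of $C_{p,\sg,\al}$ and a Harnack constant, and Chen and V\'eron \cite{CV} studied the case $\al=0$ by dynamical methods.

Our goal is to describe the singularity without any of these three assumptions. The first result removes two of them. In particular, it covers H\'enon weights.

\begin{theorem}\label{T1}
Assume \eqref{range} and $p\ne p_S(\al)$. If $u$ is a positive solution of \eqref{eq} with a non-removable singularity, then
$$
\lim_{x\to0}|x|^{\beta}u(x)=C_{p,\sg,\al}.
$$
\end{theorem}

The rest of the range \eqref{range}, together with the Yamabe case, is
\begin{equation}\label{crit}
-2\sg<\al\le0,\qquad p=p_S(\al).
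\end{equation}
Under \eqref{crit}, let $\cM$ be the set of $\psi\in C^2(\R)$ such that $0<\inf\psi\le\sup\psi<\infty$ and
\begin{equation}\label{fowler}
u_\psi(x)=|x|^{-a}\psi(-\ln|x|)
\end{equation}
solves $(-\Delta)^\sg u=|x|^\al u^p$ in $\R^n\setminus\{0\}$. We call $u_\psi$ a \emph{Fowler solution} if $\psi\in\cM$ is constant or periodic. The only constant in $\cM$ is $c_*=\Lambda(0)^{1/(p-1)}$. The next two theorems are our main results.

\begin{theorem}\label{T2}
Assume \eqref{crit}. If $u$ is a positive solution of \eqref{eq} with a non-removable singularity, then there is a Fowler solution $u_\psi$ such that
$$
u(x)=u_\psi(x)\big(1+O(|x|)\big)\qquad\text{as } x\to0.
$$
\end{theorem}

The possible limits are classified by the Hamiltonian $\cH$ defined in \eqref{ham}. Its value at $c_*$ is
$$
h_*=-\frac{p-1}{2(p+1)}\Lambda(0)^{\frac{p+1}{p-1}}.
$$

\begin{theorem}\label{T3}
Assume \eqref{crit}. Then $\cH(\cM)=[h_*,0)$, and two elements of $\cM$ have the same Hamiltonian if and only if they are translates of each other. Every $\psi\in\cM\setminus\{c_*\}$ is periodic, and is even after a translation.
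\end{theorem}

\begin{remark}
The error in Theorem \ref{T2} is optimal for $\al=0$. Indeed, the Kelvin transform of $c_*|x-e_1|^{-a}$ is the solution $c_*|x|^{-a}|x-e_1|^{-a}=c_*|x|^{-a}(1+ax_1+O(|x|^2))$. We make no claim about exponents outside \eqref{range} and \eqref{crit}.
\end{remark}

The closest earlier work on the critical case concerns $\al=0$. DelaTorre and Gonz\'alez \cite{DG} studied the equation for $\psi$, its symbol and a Hamiltonian. DelaTorre, del Pino, Gonz\'alez and Wei \cite{DDGW} constructed periodic solutions. As recorded in \cite{B1}, Cruz-Bl\'azquez, DelaTorre and Ruiz asked whether every element of $\cM$ is periodic. Andrade, DelaTorre, do \'O, Ratzkin and Wei \cite{ADDRW} obtained a classification for $\sg$ sufficiently close to $1$. For $\sg=\frac12$, where the problem is the boundary Yamabe equation, the classification and the Fowler asymptotics were proved very recently by Jin, Liao and Xiong \cite{JLiX} and by Bogo \cite{B1,B2}. K\"onig \cite{K} treated the polyharmonic equation. Theorems \ref{T2} and \ref{T3} hold for every $\sg\in(0,1)$ and allow Hardy weights. To our knowledge they are new outside the cases just listed.

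For Theorem \ref{T1} we use the Caffarelli--Silvestre extension \cite{CS}
$$
U(x,t)=p_{n,\sg}\int_{\R^n}\frac{t^{2\sg}u(y)}{(|x-y|^2+t^2)^{b}}\,dy,
$$
where $p_{n,\sg}$ gives the kernel mass one. It leads to the problem
\begin{equation}\label{ext}
\begin{cases}
-\dv(t^{1-2\sg}\nabla U)=0&\text{in }\cB_1^+,\\
\frac{\partial U}{\partial\nu^\sg}=\kappa_\sg|x|^\al U^p&\text{on } B_1\setminus\{0\}.
\end{cases}
\end{equation}
Here $\cB_1^+$ is the upper unit half-ball in $\R^{n+1}$, $\frac{\partial U}{\partial\nu^\sg}=-\lim_{t\to0^+}t^{1-2\sg}\partial_tU$ and $\kappa_\sg=\frac{\Gamma(1-\sg)}{2^{2\sg-1}\Gamma(\sg)}$. Let $U^*$ be the extension of $C_{p,\sg,\al}|x|^{-\beta}$.

\begin{theorem}\label{T4}
Assume \eqref{range} and $p\ne p_S(\al)$. If $U$ is a nonnegative weak solution of \eqref{ext} whose trace has a non-removable singularity at $0$, then $U(X)=U^*(X)(1+o(1))$ as $X\to0$.
\end{theorem}

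The last two results concern singularities at infinity and global solutions. They extend \cite[Theorems 1.6 and 1.7]{YZ}.

\begin{theorem}\label{T5}
Assume \eqref{range} or \eqref{crit}. Let $u$ be a positive solution of $(-\Delta)^\sg u=|x|^\al u^p$ in $\{|x|>1\}$. Suppose that the singularity at infinity is non-removable, that is, $|x|^{n-2\sg}u(x)$ has no finite limit as $|x|\to\infty$.
\begin{itemize}
\item[(1)] If $p\ne p_S(\al)$, then $|x|^\beta u(x)\to C_{p,\sg,\al}$ as $|x|\to\infty$.
\item[(2)] If $p=p_S(\al)$, then $u(x)=u_\psi(x)(1+O(|x|^{-1}))$ as $|x|\to\infty$ for some Fowler solution $u_\psi$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T6}
Assume \eqref{range} or \eqref{crit}. Let $u$ be a positive solution of $(-\Delta)^\sg u=|x|^\al u^p$ in $\R^n\setminus\{0\}$ with a non-removable singularity at $0$.
\begin{itemize}
\item[(1)] If $p\ne p_S(\al)$ and the singularity at infinity is non-removable, then $u=C_{p,\sg,\al}|x|^{-\beta}$.
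\item[(2)] If $p=p_S(\al)$, then $u$ is a Fowler solution.
\end{itemize}
\end{theorem}

We comment on the proofs and on the origin of the ideas. If $p\neq p_S(\al)$, the monotonicity formula of \cite{YZ} shows that blow-up limits have the form $|X|^{-\beta}\varphi(\theta)$. The difficulty is to prove that $\varphi$ is symmetric. We apply the method of moving spheres to $|X|^{-a}\varphi(\theta)$ instead of the limit itself. This creates a Hardy potential of favorable sign, and it replaces $|x|^\al$ by a weight that is always favorable. Jin, Li and Xu \cite{JLXu} used Hardy potentials in a similar way for second order equations on spheres.

If $p=p_S(\al)$, we need a substitute for the phase plane. The difference of two elements of $\cM$ solves a linear equation whose potential satisfies $|q'|\le2\sg q$. We prove that for every such potential the solutions in a space with weight $\cosh(ns/2)$ form a plane. This rests on an inequality for $\Lambda$ on the line $\re z=n/2$ (Lemma \ref{symbol}). The multiplier behind that inequality was suggested by the radial monotonicity formulas of Cabr\'e and Sire \cite{CaS} and of Frank, Lenzmann and Silvestre \cite{FLS}. It follows that nearby solutions with equal Hamiltonian are translates, and compactness then gives periodicity. This passage from local rigidity to periodicity is also the route taken in \cite{JLiX} for $\sg=\frac12$.

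Section 2 recalls known estimates and proves a moving sphere inequality. Theorem \ref{T3} is proved in Section 3, Theorems \ref{T1}, \ref{T2} and \ref{T4} in Section 4, and Theorems \ref{T5} and \ref{T6} in Section 5.

\section{Preliminaries}

We write $X=(x,t)\in\R^{n+1}_+$, $\theta=X/|X|\in\Sp^n_+$ and $\theta_1=t/|X|$. The upper half-ball of radius $R$ centered at $X_0=(x_0,0)$ is $\cB_R^+(X_0)$, and $\cB^+_R=\cB^+_R(0)$. A weak solution belongs to $W^{1,2}(t^{1-2\sg})$ on bounded sets away from the origin. It satisfies the equation against test functions that vanish near the origin and near the curved boundary. By \cite{CS}, the extension of a positive solution of \eqref{eq} is a positive weak solution of \eqref{ext} in $\cB_R^+$ for each $R<1$. The radius plays no role, because the problem is invariant under $U\mapsto\lambda^\beta U(\lambda\,\cdot)$.

We use the following known results. Part (1) is \cite[Theorem 1.3]{YZ} under \eqref{range}. In the Yamabe case it is \cite[Theorem 1.1]{CJSX} together with the remark following it. Part (2) is \cite[Propositions 3.1 and 4.1]{YZ}, and part (3) is \cite[Proposition 4.2]{YZ}.

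\begin{proposition}\label{known}
Let $U$ be a nonnegative weak solution of \eqref{ext}.
\begin{itemize}
\item[(1)] Assume \eqref{range} or \eqref{crit}. If the trace of $U$ has a non-removable singularity, then $A^{-1}|X|^{-\beta}\le U(X)\le A|X|^{-\beta}$ near $0$ for some $A\ge1$.
\item[(2)] Assume \eqref{range}, and let $V(s,\theta)=e^{-\beta s}U(e^{-s}\theta)$. The energy
$$
E(s)=\frac12\int_{\Sp^n_+}\theta_1^{1-2\sg}\big(V_s^2-|\nabla_\theta V|^2-\beta(2a-\beta)V^2\big)+\frac{\kappa_\sg}{p+1}\int_{\partial\Sp^n_+}V^{p+1}
$$
is bounded as $s\to+\infty$, and $E'(s)=2(a-\beta)\int_{\Sp^n_+}\theta_1^{1-2\sg}V_s^2$.
\item[(3)] Assume \eqref{range}. Let $\varphi\in C^2(\Sp^n_+)\cap C(\overline{\Sp^n_+})$ solve
\begin{equation}\label{sphere}
\begin{cases}
-\theta_1^{2\sg-1}\dv_\theta(\theta_1^{1-2\sg}\nabla_\theta\varphi)+\beta(2a-\beta)\varphi=0&\text{in }\Sp^n_+,\\
-\lim_{\theta_1\to0^+}\theta_1^{1-2\sg}\partial_{\theta_1}\varphi=\kappa_\sg\varphi^p&\text{on }\partial\Sp^n_+.
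\end{cases}
\end{equation}
If $\varphi$ is a positive constant on $\partial\Sp^n_+$, then $\varphi=U^*|_{\Sp^n_+}$.
\end{itemize}
\end{proposition}

We also use two standard regularity facts.
\begin{itemize}
\item[(R1)] Consider a family of solutions of \eqref{ext} that is locally uniformly bounded between positive constants away from the origin. It is locally bounded there in $W^{1,2}(t^{1-2\sg})$. Moreover, $U$, $\nabla_xU$ and $t^{1-2\sg}\partial_tU$ satisfy uniform local H\"older estimates up to the flat boundary \cite[Section 2]{JLX}.
\item[(R2)] Assume \eqref{crit}. If $u$ is a positive solution of \eqref{eq} and $A^{-1}\le|x|^au\le A$ near $0$, then $|\nabla^ku|\le C_k|x|^{-a-k}$ near $0$ for every $k$. Indeed, the solutions $r^au(r\,\cdot)$ are bounded in $\mathcal L_\sg(\R^n)$ for small $r$, and they lie between positive constants on a fixed annulus. Hence the interior Schauder estimates for $(-\Delta)^\sg$ can be iterated. For the same reason, each derivative of $\psi\in\cM$ is bounded in terms of $\inf\psi$ and $\sup\psi$.
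\end{itemize}

The next lemma supplies all the symmetry we need. Its proof follows the method of moving spheres as in \cite{LZ,JLXu,CJSX}.

\begin{lemma}\label{ms}
Let $1<p\le b/a$, $\mu\ge0$ and $0<R\le\infty$. Let $U$ be a weak solution of
\begin{equation}\label{hardy}
\begin{cases}
-\dv(t^{1-2\sg}\nabla U)=\mu\,t^{1-2\sg}|X|^{-2}U&\text{in }\cB_R^+,\\
\frac{\partial U}{\partial\nu^\sg}=\kappa_\sg|x|^{pa-b}U^p&\text{on } B_R\setminus\{0\},
\end{cases}
\end{equation}
which is positive and continuous on $\overline{\cB^+_R}\setminus\{0\}$ and has trace $u\in C^1(B_R\setminus\{0\})$. Assume one of the following:
\begin{itemize}
\item[(i)] $R=\infty$ and $U(X)\to\infty$ as $X\to0$;
\item[(ii)] $R<\infty$ and $A^{-1}\le|X|^aU\le A$ in $\cB_R^+$.
\end{itemize}
Then there is $\varepsilon>0$ such that
\begin{equation}\label{msineq}
au(x)+(x-x_0)\cdot\nabla u(x)\ge0\qquad\text{whenever } x\ne0\text{ and }|x-x_0|\le|x_0|\le\varepsilon R.
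\end{equation}
\end{lemma}

\begin{proof}
In case (ii), choose $\varepsilon$ with $(32\varepsilon)^aA^2<1$. In case (i) its value is irrelevant. Fix $X_0=(x_0,0)$ with $0<|x_0|\le\varepsilon R$. For $0<\lambda<|x_0|$ put
$$
Y^\lambda=X_0+\frac{\lambda^2(Y-X_0)}{|Y-X_0|^2},\qquad U_\lambda(Y)=\Big(\frac\lambda{|Y-X_0|}\Big)^{2a}U(Y^\lambda).
$$
We compare $U$ and $U_\lambda$ in the connected open set $D_\lambda=\{Y\in\cB^+_\lambda(X_0):|Y^\lambda|<R\}$.

The function $U_\lambda$ satisfies \eqref{hardy} with the distance to the origin replaced, in both equations, by $\rho(Y)=\lambda^{-2}|Y-X_0|^2|Y^\lambda|$. Let $Z=Y-X_0$ and $k=|Z|^2/\lambda^2\le1$. Then $\rho=|kX_0+Z|$, and
$$
|Y|^2-\rho^2=(1-k)\big((1+k)|X_0|^2+2X_0\cdot Z\big)\ge0
$$
because $|Z|\le\sqrt k\,|X_0|$. Since $\mu\ge0$ and $pa-b\le0$, we obtain in $D_\lambda$ and on its flat boundary, away from the singular points of $U_\lambda$,
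\begin{equation}\label{diff}
\begin{aligned}
-\dv\big(t^{1-2\sg}\nabla(U-U_\lambda)\big)&\le\mu\,t^{1-2\sg}|Y|^{-2}(U-U_\lambda),\\
\frac{\partial(U-U_\lambda)}{\partial\nu^\sg}&\le\kappa_\sg|y|^{pa-b}(U^p-U_\lambda^p).
\end{aligned}
\end{equation}

Let $W_\lambda=(U-U_\lambda)^+$ in $D_\lambda$, extended by zero. This function is bounded and vanishes on $|Y-X_0|=\lambda$. It also vanishes near the point $0^\lambda$, where $U_\lambda\to\infty$. In case (ii) it vanishes where $R/2\le|Y^\lambda|\le R$. Indeed, at such points $|Y^\lambda-X_0|\ge R/4$ and $|Y|\ge|x_0|/2$, so that
$$
U_\lambda(Y)\ge A^{-1}(16\varepsilon)^{-a}|x_0|^{-a}>A2^a|x_0|^{-a}\ge U(Y).
$$
Test \eqref{diff} with $\eta^2W_\lambda$, where $\eta$ cuts off a ball of radius $\delta$ about $X_0$. The error $\int t^{1-2\sg}W_\lambda^2|\nabla\eta|^2$ is $O(\delta^{n-2\sg})$. Letting $\delta\to0$, we find that $W_\lambda\in W^{1,2}(t^{1-2\sg},\R^{n+1}_+)$ and
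\begin{equation}\label{test}
\int_{\R^{n+1}_+} t^{1-2\sg}|\nabla W_\lambda|^2\le C\int_{\R^{n+1}_+} t^{1-2\sg}W_\lambda^2+C\int_{\R^n}W_\lambda(\cdot,0)^2.
\end{equation}
The constant is uniform as long as $\lambda$ stays away from $|x_0|$.

The set $I=\{\lambda\in(0,|x_0|):W_\lambda\equiv0\}$ is relatively closed. It contains all small $\lambda$: by the Poincar\'e and trace inequalities, the right side of \eqref{test} is at most $C(\lambda^2+\lambda^{2\sg})$ times the left side.

To see that $I$ is open, let $\lambda\in I$. By \eqref{diff} and the strong maximum principle, $U_\lambda>U$ in $D_\lambda$. Suppose that $\lambda_j\to\lambda$ and $W_{\lambda_j}\not\equiv0$. Normalize these functions so that the left side of \eqref{test} equals one. At each point of $\R^{n+1}_+\setminus\partial D_\lambda$ they vanish for large $j$, so they tend weakly to zero. The embedding into $L^2(t^{1-2\sg})$ and the trace map into $L^2$ are compact on half-balls. Thus the right side of \eqref{test} tends to zero, a contradiction.

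Hence $I=(0,|x_0|)$. For a unit vector $e\in\R^n$, the function $g(r)=r^au(x_0+re)$ therefore satisfies $g(r)\le g(\lambda^2/r)$ for $r$ slightly less than $\lambda$. So $g'(\lambda)\ge0$. This is \eqref{msineq} for $0<|x-x_0|<|x_0|$, and the remaining cases follow by continuity.
\end{proof}

The asymptotic symmetry in part (2) below is due to \cite{CJSX,LB}. We derive it together with the bounds on the radial derivative.

\begin{corollary}\label{sym}
\begin{itemize}
\item[(1)] In case (i) of Lemma \ref{ms}, $u$ is radial and $-2au\le x\cdot\nabla u\le0$.
\item[(2)] Assume \eqref{crit}. Let $u$ be a positive solution of \eqref{eq} with a non-removable singularity, and let $\bar u$ be its spherical average. Then, near $0$,
$$
u(x)=\bar u(|x|)(1+O(|x|)),\qquad -2au\le x\cdot\nabla u\le C|x|u.
$$
\end{itemize}
\end{corollary}

\begin{proof}
(1) The choice $x_0=x/2$ in \eqref{msineq} gives $x\cdot\nabla u\ge-2au$. Next take $x_0=re$ with $e\cdot x>0$, and let $r\to\infty$. We get $e\cdot\nabla u(x)\le0$ for all such $e$. Hence $\nabla u(x)$ is a nonpositive multiple of $x$.

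(2) Here $pa-b=\al$. By Proposition \ref{known}(1), case (ii) of the lemma applies with $\mu=0$ and a small $R$. Let $r=\varepsilon R$ and $0<|x|\le r/2$. The choices $x_0=x/2$ and $x_0=rx/|x|$ give the two bounds on $x\cdot\nabla u$. If $e$ is a unit vector orthogonal to $x$, the choice $x_0=(x+re)/2$ and (R2) give
$$
r\,e\cdot\nabla u\le2au+x\cdot\nabla u\le Cu.
$$
So the tangential gradient of $\ln u$ is bounded, which proves the first assertion.
\end{proof}

\section{Classification of Fowler Solutions}

In this section we assume \eqref{crit}. Thus $p>1$ and $(p-1)a\le2\sg$. We write $T_\tau v=v(\cdot+\tau)$ and call $\{T_\tau v:\tau\in\R\}$ the orbit of $v$.

Recall that $(-\Delta)^\sg|x|^{-a-z}=\Lambda(z)|x|^{-b-z}$ for $-a<z<a$; see \cite[Lemma 3.1]{F}. Using the case $z=0$ and polar coordinates, as in \cite{DDGW}, we find
$$
(-\Delta)^\sg\big(|x|^{-a}v(-\ln|x|)\big)=|x|^{-b}(Pv)(-\ln|x|),
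$$
where
\begin{equation}\label{P}
Pv(s)=\Lambda(0)v(s)+\int_0^\infty K(r)\big(2v(s)-v(s+r)-v(s-r)\big)\,dr
\end{equation}
and $K(r)=c_{n,\sg}\int_{\Sp^{n-1}}(2\cosh r-2e\cdot e_1)^{-b}de$. The kernel is positive. It is $O(r^{-1-2\sg})$ as $r\to0$ and $O(e^{-br})$ as $r\to\infty$. The equation for $\psi$ in \eqref{fowler} is
\begin{equation}\label{ode}
P\psi=\psi^p\qquad\text{in }\R.
\end{equation}
By analytic continuation, $Pe^{zs}=\Lambda(z)e^{zs}$ for $|\re z|<b$. The only zeros of $\Lambda$ in this strip are the simple zeros $\pm a$. Note that $a<n/2<b$.

We start with the inequality on which the section is based. Let $m(\xi)=\Lambda(\frac n2+i\xi)$ for $\xi\in\R$. This function has no zeros, so by Stirling's formula $|m(\xi)|$ is comparable to $(1+|\xi|)^{2\sg}$. Put $m_0=\min|m|>0$.

\begin{lemma}\label{symbol}
For every $\xi\in\R$,
$$
\re\big[(\sg-i\xi)m(\xi)\big]\le-\sg|m(\xi)|.
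$$
\end{lemma}

\begin{proof}
By conjugation we may assume $\xi\ge0$. Let $R_k=\Gamma(\frac{k+\sg+i\xi}2)/\Gamma(\frac{k-\sg+i\xi}2)$ for $k\ge2$. The relation $\Gamma(z+1)=z\Gamma(z)$ gives
$$
-(\sg-i\xi)m(\xi)=2^{2\sg}(\sg+i\xi)R_n\overline{R_2}.
$$
For $x>0$ we have $\operatorname{Im}\frac{\Gamma'}{\Gamma}(x+iy)=\sum_{j\ge0}\frac y{(x+j)^2+y^2}$. Integrating in $x$, we see that an argument of $R_k$ is
$$
\vartheta_k=\sum_{j\ge0}\int_{k+2j-\sg}^{k+2j+\sg}\frac{\xi}{r^2+\xi^2}\,dr.
$$
The integrand is nonincreasing in $r$. Since $\sg<1$, the intervals are disjoint and lie in $(\sg,\infty)$. Therefore
$$
0\le\vartheta_n\le\vartheta_2\le\int_\sg^\infty\frac{\xi}{r^2+\xi^2}\,dr=\arctan\frac\xi\sg.
$$
So $-(\sg-i\xi)m(\xi)$ has an argument in $[0,\arctan(\xi/\sg)]$. The cosine of this argument is at least $\sg/|\sg-i\xi|$, and the lemma follows.
\end{proof}

We introduce the Hilbert spaces of real functions
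$$
\begin{aligned}
\cX_\pm&=e^{\pm ns/2}H^{3+2\sg}(\R),&\qquad \cX&=\cosh(ns/2)H^{3+2\sg}(\R),\\
\cY_\pm&=e^{\pm ns/2}H^{3}(\R),&\qquad \cY&=\cosh(ns/2)H^{3}(\R).
\end{aligned}
$$
In each case the norm of a function is the Sobolev norm of its quotient by the weight. The spaces $\cX_\pm$ embed continuously in $\cX$. Splitting the hyperbolic cosine gives a bounded linear decomposition $\cX=\cX_++\cX_-$. The same holds for $\cY$. Every $w\in\cX$ is $C^2$ and satisfies
\begin{equation}\label{emb}
|w|+|w'|+|w''|\le C\|w\|_\cX\cosh(ns/2).
\end{equation}
In particular, \eqref{P} converges for $w\in\cX$. By Fourier inversion, $P(e^{ns/2}\omega)=e^{ns/2}M\omega$, where $M$ is the Fourier multiplier with symbol $m$. Since $P$ commutes with reflection, $P$ is bounded from $\cX_\pm$ to $\cY_\pm$ and from $\cX$ to $\cY$.

We call $q\in W^{3,\infty}(\R)$ \emph{admissible} if
$$
|q'|\le2\sg q+\sg m_0\qquad\text{in }\R,
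$$
and we write $N(q)=\{w\in\cX:Pw=qw\}$.

\begin{proposition}\label{linear}
Let $q$ be admissible.
\begin{itemize}
\item[(1)] The operators $P-q:\cX_\pm\to\cY_\pm$ are invertible. The norms of their inverses $G_\pm$ are bounded in terms of $n$, $\sg$ and $\|q\|_{W^{3,\infty}}$.
\item[(2)] $\dim N(q)=2$.
\item[(3)] Let $q_k$ be admissible and bounded in $W^{3,\infty}$, with $q_k\to q$ in $W^{3,\infty}_{loc}$. Let $w_k$ be bounded in $\cX$, with $(P-q_k)w_k\to0$ in $\cY$. Then a subsequence of $w_k$ converges strongly in $\cX$ to an element of $N(q)$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) By reflection it suffices to treat $\cX_+$, that is, the operator $M-q:H^{3+2\sg}\to H^3$. Let $f=(M-q)\omega$, and multiply by $\omega'+\sg\omega$. Plancherel's theorem, Lemma \ref{symbol} and admissibility give
$$
\int(\sg f-f')\omega=\int f(\omega'+\sg\omega)\le-\sg m_0\int\omega^2-\int\Big(\sg q-\frac{q'}2\Big)\omega^2\le-\frac{\sg m_0}2\int\omega^2.
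$$
Hence $\|\omega\|_{L^2}\le C\|f\|_{H^1}$. We also have $\|\omega\|_{H^{3+2\sg}}\le C\|M\omega\|_{H^3}\le C\|f\|_{H^3}+C\|\omega\|_{H^3}$. Interpolation now gives $\|\omega\|_{H^{3+2\sg}}\le C\|f\|_{H^3}$. The same estimate holds for the admissible potentials $\lambda q$, $0\le\lambda\le1$, and $M$ is invertible. The method of continuity proves (1).

(2) By (1) and the decomposition of $\cY$, each operator $L_\lambda=P-\lambda q:\cX\to\cY$ has a right inverse, with norm bounded as in (1). The orthogonal projection onto its kernel is $I-L_\lambda^*(L_\lambda L_\lambda^*)^{-1}L_\lambda$. This is norm continuous in $\lambda$, so its rank is constant. It remains to treat $q=0$.

We have $e^{\pm as}\in N(0)$. Conversely, let $w=w_++w_-\in N(0)$ with $w_\pm\in\cX_\pm$. Then $g=Pw_+=-Pw_-$ lies in $\cY_+\cap\cY_-$, and $w=G_+g-G_-g$. For $g\in C_c^\infty(\R)$ and $\hat g(z)=\int e^{-zs}g(s)\,ds$, we have
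$$
G_\pm g(s)=\frac1{2\pi i}\int_{\re z=\pm n/2}\frac{e^{zs}\hat g(z)}{\Lambda(z)}\,dz.
$$
By the residue theorem, $G_+g-G_-g$ is a linear combination of $e^{as}$ and $e^{-as}$. By density this holds for all $g\in\cY_+\cap\cY_-$. Thus $\dim N(0)=2$.

(3) Let $S_k:\cY\to\cX$ be uniformly bounded right inverses of $P-q_k$, and let $z_1,z_2$ be a basis of $N(q)$. By dominated convergence, $(q-q_k)z_i\to0$ in $\cY$. Hence the functions $z_i^k=z_i-S_k((q-q_k)z_i)$, which belong to $N(q_k)$, converge to $z_i$ in $\cX$. By (2) they form a basis of $N(q_k)$ for large $k$. So
$$
w_k=S_k(P-q_k)w_k+c_1^kz_1^k+c_2^kz_2^k
$$
with bounded coefficients. The first term tends to zero, and (3) follows.
\end{proof}

Next we define the Hamiltonian. Let $J(r)=\int_r^\infty K$. Then $\int_0^\infty rJ(r)e^{nr/2}dr<\infty$, so by \eqref{emb} the symmetric bilinear form
$$
Q(v,w)=\frac12\int_0^\infty\!\!\int_0^\infty J(r+s)\big(v'(-r)w'(s)+w'(-r)v'(s)\big)\,dr\,ds
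$$
is bounded on $\cX$. We set
\begin{equation}\label{ham}
\cH(v)=Q(v,v)-\frac{\Lambda(0)}2v(0)^2+\frac{v(0)^{p+1}}{p+1}.
\end{equation}
This is a smooth functional on $\{v\in\cX:v(0)>0\}$. The same formulas make sense for any $v\in C^2(\R)$ with $|v|+|v'|\le C\cosh(ns/2)$. For such $v$, Fubini's theorem gives
$$
Q(T_\tau v,T_\tau v)=\int_0^\infty K(r)\int_{\tau-r}^\tau v'(s)\big(v(s+r)-v(\tau)\big)\,ds\,dr.
$$
The $\tau$-derivative of the inner integral is $v'(\tau)(v(\tau+r)+v(\tau-r)-2v(\tau))$. Therefore
\begin{equation}\label{dQ}
\frac d{d\tau}Q(T_\tau v,T_\tau v)=-v'(\tau)\big(Pv-\Lambda(0)v\big)(\tau),
\end{equation}
and, if $v$ is positive,
\begin{equation}\label{dH}
\frac d{d\tau}\cH(T_\tau v)=-v'(\tau)(Pv-v^p)(\tau).
\end{equation}
In particular, $\cH$ is constant on each orbit in $\cM$.

\begin{lemma}\label{apriori}
Every $\psi\in\cM$ satisfies $|\psi'|\le a\psi$. Every positive $C^2$ solution of \eqref{ode} with $|\psi'|\le a\psi$ satisfies
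$$
\sup\psi\le C,\qquad|\cH(\psi)|\le C(\inf\psi)^2,
$$
where $C=C(n,\sg,p)$.
\end{lemma}

\begin{proof}
If $\psi\in\cM$, the extension of $u_\psi$ is comparable to $|X|^{-a}$. Corollary \ref{sym}(1) with $\mu=0$ gives $|\psi'|\le a\psi$.

This inequality implies $e^{-a|r|}\le\psi(s+r)/\psi(s)\le e^{a|r|}$. Fix a nonnegative $\zeta\in C_c^\infty(\R)$, $\zeta\not\equiv0$. Since $|P\zeta(r)|\le Ce^{-b|r|}$,
$$
c\,\psi(s)^p\le\int\psi(s+r)^p\zeta(r)\,dr=\int\psi(s+r)P\zeta(r)\,dr\le C\psi(s).
$$
So $\psi\le C$. Finally, $|\psi'(s+r)|\le a\psi(s)e^{a|r|}$ and \eqref{dH} give $|\cH(\psi)|=|\cH(T_s\psi)|\le C\psi(s)^2$ for every $s$.
\end{proof}

For $A>1$ put $\delta_A=\sg m_0/(p(p-1)A^{p-1})$, and define
$$
\cV_A=\big\{v\in W^{5,\infty}(\R):\ v\ge A^{-1},\ \ \|v^{(j)}\|_{L^\infty}\le A\ \ (0\le j\le5),\ \ |v'|\le(a+\delta_A)v\big\}.
$$
This set is translation invariant. Since $3+2\sg<5$, it is compact in $\cX$, and on $\cV_A$ convergence in $\cX$ is equivalent to convergence in $C^4_{loc}$. The subset $\cM\cap\cV_A$ is closed. By Lemma \ref{apriori} and (R2), any subset of $\cM$ with a common positive lower bound lies in some $\cV_A$.

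For $v,\phi\in\cV_A$ we write
$$
v^p-\phi^p=q[v,\phi]\,(v-\phi),\qquad q[v,\phi]=p\int_0^1\big(\lambda v+(1-\lambda)\phi\big)^{p-1}d\lambda.
$$
These potentials are bounded in $W^{3,\infty}$. They are admissible, because
$$
|q'|\le(p-1)(a+\delta_A)q\le2\sg q+\sg m_0.
$$
If $v_k,\phi_k\in\cV_A$ both converge to $\psi$, then $q[v_k,\phi_k]\to p\psi^{p-1}$ in $C^3_{loc}$. Thus Proposition \ref{linear}(3) applies to these potentials.

\begin{lemma}\label{nondeg}
\begin{itemize}
\item[(1)] Let $\psi\in\cM$ be nonconstant. If $w\in N(p\psi^{p-1})$ and $D\cH(\psi)w=0$, then $w$ is a multiple of $\psi'$.
\item[(2)] The function $\Theta(\xi)=\Lambda(i\xi)$ satisfies $\Theta'>0$ on $(0,\infty)$, and $\Theta(\xi_0)=p\Lambda(0)$ for a unique $\xi_0>0$. The space $N(pc_*^{p-1})$ is spanned by $\cos\xi_0s$ and $\sin\xi_0s$. On this space the form
$$
B(w,\tilde w)=Q(w,\tilde w)+\frac{p-1}2\Lambda(0)w(0)\tilde w(0)
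$$
is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $q=p\psi^{p-1}$. We have $\psi'\in N(q)$, and $D\cH(\psi)\psi'=0$ by \eqref{dH}. As $\dim N(q)=2$, it suffices to show that $D\cH(\psi)$ does not vanish on all of $N(q)$. Polarizing \eqref{dQ} and using \eqref{ode}, we get for $w\in\cX$
$$
\frac d{d\tau}\big[D\cH(T_\tau\psi)T_\tau w\big]=-\psi'(\tau)(Pw-qw)(\tau).
$$
Choose $g\in C_c^\infty(\R)$ with $\int\psi'g\ne0$, and let $w_\pm=G_\pm g$. The functionals $D\cH(T_\tau\psi)$ are uniformly bounded on $\cX$, and $\|T_\tau w_\pm\|_\cX\le Ce^{\pm n\tau/2}$. Integrating over half-lines gives
$$
D\cH(\psi)w_+=-\int_{-\infty}^0\psi'g,\qquad D\cH(\psi)w_-=\int_0^\infty\psi'g.
$$
So $w_--w_+\in N(q)$ and $D\cH(\psi)(w_--w_+)=\int\psi'g\ne0$.

(2) The product formula for the Gamma function gives
$$
\Theta(\xi)=\Lambda(0)\prod_{j\ge0}\frac{1+\xi^2/(a+2j)^2}{1+\xi^2/(b+2j)^2}.
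$$
Hence $\Theta'>0$ on $(0,\infty)$. Since $\Theta(\xi)\to\infty$, the number $\xi_0$ exists and is unique. As $pc_*^{p-1}=p\Lambda(0)$, Proposition \ref{linear}(2) identifies the kernel.

By \eqref{dQ}, $B(T_\tau w,T_\tau w)$ does not depend on $\tau$ when $w$ is in the kernel. It therefore suffices to consider $w=\cos\xi_0s$. Averaging in $\tau$ over a period, we find
$$
B(w,w)=\frac{\xi_0^2}2\int_0^\infty rJ(r)\cos(\xi_0r)\,dr+\frac{\Theta(\xi_0)-\Theta(0)}4.
$$
By \eqref{P} and an integration by parts, $\Theta(\xi)-\Theta(0)=2\xi\int_0^\infty J(r)\sin(\xi r)\,dr$. Differentiating this identity shows that $B(w,w)=\frac14\xi_0\Theta'(\xi_0)>0$.
\end{proof}

We can now prove that the Hamiltonian determines the orbit locally. The estimate is stated for approximate solutions, so that it can be used again in Section 4.

\begin{proposition}\label{stab}
Let $\psi\in\cM\cap\cV_A$. There are a neighborhood $\mathcal O$ of $\psi$ in $\cV_A$, for the topology of $\cX$, and a constant $C$ with the following properties.
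\begin{itemize}
\item[(1)] If $\psi$ is nonconstant, then for all $v\in\mathcal O$ and $\phi\in\mathcal O\cap\cM$,
$$
\min_{|\tau|\le1}\|v-T_\tau\phi\|_\cX\le C\big(\|Pv-v^p\|_\cY+|\cH(v)-\cH(\phi)|\big).
$$
\item[(2)] If $\psi=c_*$, then for all $v\in\mathcal O$,
$$
\|v-c_*\|^2_\cX\le C\big(\|Pv-v^p\|^2_\cY+|\cH(v)-h_*|\big).
$$
\end{itemize}
\end{proposition}

\begin{proof}
(1) Otherwise there are $v_k,\phi_k\to\psi$ that violate the estimate with $C=k$. Fix $s_0$ with $\psi'(s_0)\ne0$. For large $k$ there are $\tau_k\to0$ such that $\phi_k(s_0+\tau_k)=v_k(s_0)$. Replace $\phi_k$ by $T_{\tau_k}\phi_k$. Then $d_k=\|v_k-\phi_k\|_\cX>0$, and
$$
\|Pv_k-v_k^p\|_\cY+|\cH(v_k)-\cH(\phi_k)|\le d_k/k.
$$
The functions $w_k=(v_k-\phi_k)/d_k$ satisfy $(P-q[v_k,\phi_k])w_k\to0$ in $\cY$. By Proposition \ref{linear}(3), a subsequence converges in $\cX$ to some $w\in N(p\psi^{p-1})$ with $\|w\|_\cX=1$ and $w(s_0)=0$. Since $\cH$ is $C^1$, we also have $D\cH(\psi)w=0$. By Lemma \ref{nondeg}(1), $w$ is a multiple of $\psi'$. Evaluating at $s_0$ gives $w=0$, a contradiction.

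(2) Otherwise there are $v_k\to c_*$ with $d_k=\|v_k-c_*\|_\cX>0$, $\|Pv_k-v_k^p\|_\cY=o(d_k)$ and $\cH(v_k)-h_*=o(d_k^2)$. As before, a subsequence of $(v_k-c_*)/d_k$ converges to a nonzero $w\in N(pc_*^{p-1})$. Taylor's formula gives
$$
\cH(v_k)-h_*=B(v_k-c_*,v_k-c_*)+O(d_k^3).
$$
Hence $B(w,w)=0$, which contradicts Lemma \ref{nondeg}(2).
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.} Write $\cM_h=\{\psi\in\cM:\cH(\psi)=h\}$.

\medskip
{\it Step 1. Every nonconstant $\psi\in\cM$ is periodic.}

Choose $A$ with $\psi\in\cV_A$. By compactness there are $s_k\to\infty$ such that $T_{s_k}\psi\to\phi\in\cM\cap\cV_A$, and $\cH(\phi)=\cH(\psi)$. If $\phi=c_*$, then Proposition \ref{stab}(2) gives $\psi=c_*$, which is excluded. So Proposition \ref{stab}(1) applies at $\phi$. For large $k$ it gives $T_{s_k-\tau_k}\psi=\phi$ with $|\tau_k|\le1$. Since $s_k-\tau_k\to\infty$, the function $\psi$ is periodic.

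\medskip
{\it Step 2. Let $\psi\in\cM_{h_0}$ be nonconstant. For $h$ near $h_0$ there are nonconstant $\psi_h\in\cM_h$, with a common positive lower bound, such that $\psi_{h_0}=\psi$. Both $\psi_h\in\cX$ and a period of $\psi_h$ depend continuously on $h$.}

We may assume $\psi'(0)\ne0$. Write $\psi(s)=f_0(\omega_0s)$, where $\omega_0>0$ and $f_0$ is a function on $\mathbb T=\R/2\pi\mathbb Z$. Let $P_\omega$ be the multiplier on $\mathbb T$ with the real even symbol $\Theta(\omega j)$, $j\in\mathbb Z$. Then $P(f(\omega\,\cdot))=(P_\omega f)(\omega\,\cdot)$. Near $(f_0,\omega_0,0)$ consider the map
$$
\Phi(f,\omega,\ell)=\big(P_\omega f-f^p+\ell f_0',\ \ \cH(f(\omega\,\cdot)),\ \ f(0)\big)
$$
from $H^{8+2\sg}(\mathbb T)\times\R^2$ to $H^8(\mathbb T)\times\R^2$. Stirling's formula gives $|\xi^j\Theta^{(j)}(\xi)|\le C_j(1+|\xi|)^{2\sg}$, and $(f,\omega)\mapsto f(\omega\,\cdot)$ is $C^1$ with values in $\cX$. Hence $\Phi$ is $C^1$. Its derivative at $(f_0,\omega_0,0)$ is a compact perturbation of the isomorphism $(\dot f,\dot\omega,\dot\ell)\mapsto(P_{\omega_0}\dot f,\dot\omega,\dot\ell)$.

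Let $(\dot f,\dot\omega,\dot\ell)$ be in the kernel of this derivative. The first component reads
$$
(P_{\omega_0}-pf_0^{p-1})\dot f+\dot\omega\,(\partial_\omega P_\omega)|_{\omega_0}f_0+\dot\ell f_0'=0.
$$
The first term is orthogonal to $f_0'$ because $(P_{\omega_0}-pf_0^{p-1})f_0'=0$. The second is orthogonal to $f_0'$ because the symbol is real and even. Thus $\dot\ell=0$. It follows that
$$
w(s)=\dot f(\omega_0s)+\dot\omega\,sf_0'(\omega_0s)
$$
belongs to $N(p\psi^{p-1})$. The other two components give $D\cH(\psi)w=0$ and $w(0)=0$. By Lemma \ref{nondeg}(1), $w=0$. Since $sf_0'(\omega_0s)$ is unbounded, $\dot\omega=0$, and then $\dot f=0$.

By the inverse function theorem, $\Phi(f,\omega,\ell)=(0,h,f_0(0))$ has a solution depending continuously on $h$ near $h_0$. Multiplying the first equation by $f'$ and integrating gives $\ell\int f_0'f'=0$, so $\ell=0$. We take $\psi_h=f(\omega\,\cdot)$.

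\medskip
{\it Step 3. We have $\cH(\cM)\subset[h_*,0)$ and $\cM_{h_*}=\{c_*\}$. The number of orbits in $\cM_h$ is the same for all $h\in(h_*,0)$.}

Let $h_0\notin\{0,h_*\}$. By Lemma \ref{apriori}, all the sets $\cM_h$ with $h$ near $h_0$ lie in one $\cV_A$. By Proposition \ref{stab}(1), each orbit is open in the compact set $\cM_{h_0}$. So there are finitely many orbits, possibly none. Let $\psi^1,\dots,\psi^d$ represent them, and let $\psi^i_h$ be given by Step 2.

As $h\to h_0$, the orbit of $\psi^i_h$ converges to that of $\psi^i$ in the Hausdorff distance. Hence these $d$ orbits are distinct for $h$ near $h_0$. Conversely, let $h_k\to h_0$ and $\phi_k\in\cM_{h_k}$. After a translation and along a subsequence, $\phi_k\to\psi^i$ for some $i$. By Proposition \ref{stab}(1), $\phi_k$ is then a translate of $\psi^i_{h_k}$ for large $k$. So the number of orbits in $\cM_h$ is locally constant on $\R\setminus\{0,h_*\}$.

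By Lemma \ref{apriori}, $\cH$ is bounded on $\cM$. It follows that $\cM_h$ is empty for all $h<h_*$ and all $h>0$. By Step 2, the levels $h_*$ and $0$ then contain no nonconstant solution.

\medskip
{\it Step 4. This number is one.}

Consider the equation $P_\omega f=f^p$ for even functions on $\mathbb T$. Its linearization at $f=c_*$, $\omega=\xi_0$ has the symbol $\Theta(\xi_0j)-\Theta(\xi_0)$, which vanishes only for $j=\pm1$. The kernel and the cokernel are spanned by the cosine, and the transversality condition is $\Theta'(\xi_0)\ne0$. The Crandall--Rabinowitz theorem on bifurcation from a simple eigenvalue \cite{CR} gives a nonconstant element of $\cM$. By Step 3 the number is at least one.

Suppose that it is at least two. Take $h_k\downarrow h_*$ and distinct $\phi_k,\tilde\phi_k\in\cM_{h_k}$, both attaining their maximum at $0$. By Lemma \ref{apriori} they lie in one $\cV_A$, and by Step 3 they converge to $c_*$. Put
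$$
w_k=\phi_k-c_*,\qquad\tilde w_k=\tilde\phi_k-c_*,\qquad r_k=\|w_k\|_\cX+\|\tilde w_k\|_\cX,\qquad d_k=\|w_k-\tilde w_k\|_\cX.
$$
We have $w_k'(0)=\tilde w_k'(0)=0$. Moreover, \eqref{P} gives $\phi_k(0)^p\ge\Lambda(0)\phi_k(0)$, so $w_k(0)\ge0$. Likewise $\tilde w_k(0)\ge0$. Let $z$ be the positive multiple of $\cos\xi_0s$ with $\|z\|_\cX=1$. By Proposition \ref{linear}(3) and Lemma \ref{nondeg}(2), along a subsequence,
$$
\frac{w_k}{\|w_k\|_\cX}\to z,\qquad\frac{\tilde w_k}{\|\tilde w_k\|_\cX}\to z,\qquad\frac{w_k-\tilde w_k}{d_k}\to\pm z\qquad\text{in }\cX.
$$
On the other hand, Taylor's formula gives
$$
0=\cH(\phi_k)-\cH(\tilde\phi_k)=B(w_k+\tilde w_k,w_k-\tilde w_k)+O(r_k^2d_k).
$$
Dividing by $r_kd_k$ and passing to the limit, we get $B(z,z)=0$, a contradiction.

Finally, if $\psi\in\cM$, then $\psi(-\,\cdot)$ belongs to $\cM$ and has the same Hamiltonian. So $\psi(-s)=\psi(s+\tau)$ for some $\tau$, and $T_{\tau/2}\psi$ is even. \hfill$\square$

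\section{Precise Asymptotic Behavior}

We first treat $p\ne p_S(\al)$. The new ingredient is that the boundary values in Proposition \ref{known}(3) are automatically constant.

\begin{proposition}\label{rigid}
Assume \eqref{range}. Let $\varphi\in C^2(\Sp^n_+)\cap C(\overline{\Sp^n_+})$ be a weak solution of \eqref{sphere} that is positive on $\overline{\Sp^n_+}$ and has $C^1$ boundary values. Then $\varphi=U^*|_{\Sp^n_+}$.
\end{proposition}

\begin{proof}
In polar coordinates,
$$
t^{2\sg-1}\dv(t^{1-2\sg}\nabla\,\cdot\,)=\partial_r^2+\frac{2a+1}r\partial_r+\frac1{r^2}\theta_1^{2\sg-1}\dv_\theta(\theta_1^{1-2\sg}\nabla_\theta\,\cdot\,).
$$
Therefore $W(X)=|X|^{-a}\varphi(\theta)$ satisfies
$$
-\dv(t^{1-2\sg}\nabla W)=(a-\beta)^2\,t^{1-2\sg}|X|^{-2}W,\qquad
\frac{\partial W}{\partial\nu^\sg}=\kappa_\sg|x|^{-b}\varphi^p=\kappa_\sg|x|^{pa-b}W^p.
$$
This is \eqref{hardy} with $R=\infty$ and $\mu=(a-\beta)^2$. By Corollary \ref{sym}(1) the trace of $W$ is radial, so $\varphi$ is constant on $\partial\Sp^n_+$. Now apply Proposition \ref{known}(3).
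\end{proof}

\noindent{\bf Proof of Theorems \ref{T4} and \ref{T1}.} We use the blow-up argument of \cite{YZ}. Let $U^\lambda(X)=\lambda^\beta U(\lambda X)$, and let $\lambda_k\to0$. By Proposition \ref{known}(1) and (R1), a subsequence of $U^{\lambda_k}$ converges, locally uniformly in $\overline{\R^{n+1}_+}\setminus\{0\}$, to a weak solution $U^0$. This limit is comparable to $|X|^{-\beta}$ and has a $C^1$ trace. Since $\beta\ne a$, Proposition \ref{known}(2) gives
$$
\int_S^\infty\!\!\int_{\Sp^n_+}\theta_1^{1-2\sg}V_s^2\to0\qquad\text{as } S\to\infty.
$$
By weak lower semicontinuity, $U^0=|X|^{-\beta}\varphi(\theta)$ for some $\varphi$, and $\varphi$ solves \eqref{sphere}. Proposition \ref{rigid} shows that $U^0=U^*$. The limit does not depend on the sequence, so $U^\lambda\to U^*$ uniformly on $\overline{\Sp^n_+}$ as $\lambda\to0$. This is Theorem \ref{T4}. Applying it to the extension of $u$ and setting $t=0$ gives Theorem \ref{T1}. \hfill$\square$

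\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}

\medskip
{\it Step 1. Reduction to an approximate solution of \eqref{ode}.}

Let $v_0(s)=e^{-as}\bar u(e^{-s})$. By Proposition \ref{known}(1) and (R2), for large $s$ this function lies between positive constants and has bounded derivatives of every order. By Corollary \ref{sym}(2),
\begin{equation}\label{v0}
|v_0'|\le(a+Ce^{-s})v_0,\qquad e^{-as}u(e^{-s}y)=v_0(s)+O(e^{-s})\quad\text{uniformly for } y\in\Sp^{n-1}.
\end{equation}
Spherical averaging commutes with $(-\Delta)^\sg$. So $Pv_0(s)$ is the average of $(e^{-as}u(e^{-s}y))^p$ over $y\in\Sp^{n-1}$. The last error term in \eqref{v0} has average zero, and hence
$$
Pv_0=v_0^p+O(e^{-2s})\qquad\text{as } s\to\infty.
$$

Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For large $S$, define a positive function $v$ on $\R$ by
$$
v=v_0\ \text{ on }[S+1,\infty),\qquad(\ln v)'=\chi(\cdot-S)(\ln v_0)',
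$$
so that $v$ is constant on $(-\infty,S]$. The functions $v$, $1/v$ and all derivatives of $v$ are bounded independently of $S$. Choosing first $A$ and then $S$ large, we obtain $v\in\cV_A$ from \eqref{v0}.

Let $g=Pv-v^p$. The condition $u\in\mathcal L_\sg(\R^n)$ means that $\int e^{-b|s|}v_0\,ds<\infty$. Thus
$$
Pv(s)-Pv_0(s)=\int_{-\infty}^{S+1}K(s-r)(v_0-v)(r)\,dr=O(e^{-bs})\qquad\text{as }s\to\infty.
$$
So $g=O(e^{-\min\{2,b\}s})$ as $s\to\infty$, and $\min\{2,b\}>1$. The function $g$ and all its derivatives are bounded on $\R$. By interpolation on unit intervals, each derivative of $g$ decays at any exponential rate less than $\min\{2,b\}$. In particular, $e^sg\in H^3(\R)$. Since $n\ge2$, the function $e^{-s}/\cosh(ns/2)$ is bounded together with its derivatives. Therefore
\begin{equation}\label{err}
\|T_\tau g\|_\cY\le C\|e^sT_\tau g\|_{H^3}\le Ce^{-\tau}.
\end{equation}
By \eqref{dH}, $\cH(T_\tau v)$ has a limit $h$ as $\tau\to\infty$, and
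\begin{equation}\label{Herr}
|\cH(T_\tau v)-h|\le Ce^{-\tau}\sup_{s\ge\tau}|v'(s)|.
\end{equation}
The curve $T_\tau v$ stays in the compact set $\cV_A$, and all its limit points as $\tau\to\infty$ lie in $\cM_h$. By Theorem \ref{T3}, $\cM_h$ is the orbit of a single function $\psi\in\cV_A$, which is constant or periodic. Hence $\operatorname{dist}_\cX(T_\tau v,\cM_h)\to0$.

\medskip
{\it Step 2. The case $\psi=c_*$.}

Let $D(\tau)=\sup_{\tau'\ge\tau}\|T_{\tau'}v-c_*\|_\cX$. By \eqref{emb}, $\sup_{s\ge\tau}|v'(s)|\le CD(\tau)$. For large $\tau$, Proposition \ref{stab}(2), \eqref{err} and \eqref{Herr} give
$$
D(\tau)^2\le Ce^{-2\tau}+Ce^{-\tau}D(\tau).
$$
So $D(\tau)\le Ce^{-\tau}$, and $v(s)=c_*+O(e^{-s})$.

\medskip
{\it Step 3. The case of nonconstant $\psi$.}

Cover the orbit of $\psi$ by finitely many of the neighborhoods in Proposition \ref{stab}(1). By \eqref{err} and \eqref{Herr}, for each large integer $k$ there is $\tau_k\in\R$ with
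\begin{equation}\label{phase}
\|T_kv-T_{k+\tau_k}\psi\|_\cX\le Ce^{-k}.
\end{equation}
Since $T_1$ is bounded on $\cX$, it follows that
$$
\|T_{k+1+\tau_k}\psi-T_{k+1+\tau_{k+1}}\psi\|_\cX\le Ce^{-k}.
$$
Let $L$ be the least period of $\psi$. The map $\tau\mapsto T_\tau\psi$ is an injective $C^1$ immersion of $\R/L\mathbb Z$ into $\cX$, so it is bi-Lipschitz. After adding multiples of $L$ to the $\tau_k$, we get $|\tau_{k+1}-\tau_k|\le Ce^{-k}$. Thus $\tau_k=\tau_\infty+O(e^{-k})$ for some $\tau_\infty$. By \eqref{phase} and \eqref{emb},
$$
v(s)=\psi(s+\tau_\infty)+O(e^{-s}).
$$

In both cases the theorem now follows from \eqref{v0}, since $\inf\psi>0$. \hfill$\square$

\section{Isolated Singularities at Infinity and Global Solutions}

The Kelvin transform $\tilde u(x)=|x|^{-2a}u(x/|x|^2)$ preserves $\mathcal L_\sg(\R^n)$. It changes the exponents $\al$ and $\beta$ of the equation into
$$
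\tilde\al=p(n-2\sg)-(n+2\sg+\al),\qquad\tilde\beta=2a-\beta.
$$
Condition \eqref{range} is equivalent to $1<p<b/a$ and $0<\beta<2a$. Condition \eqref{crit} is equivalent to $1<p\le b/a$ and $\beta=a$. Both are therefore preserved, and so is the condition $\beta\neq a$. Since $\Lambda$ is even, $C_{p,\sg,\tilde\al}=C_{p,\sg,\al}$.

\medskip
\noindent{\bf Proof of Theorem \ref{T5}.} The function $\tilde u$ has a non-removable singularity at $0$. Apply Theorem \ref{T1} or Theorem \ref{T2} to $\tilde u$, and transform back. In the critical case, the Kelvin transform of $u_\psi$ is the Fowler solution $u_{\psi(-\,\cdot)}$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T6}.} Let $U$ be the extension of $u$.

(1) The functions $V$ and $E$ of Proposition \ref{known}(2) are now defined for all $s\in\R$, and by scaling the formula for $E'$ holds on $\R$. The Kelvin transform $|X|^{-2a}U(X/|X|^2)$ solves \eqref{ext} with $\tilde\al$ in place of $\al$. It corresponds to $V(-s,\theta)$, and problem \eqref{sphere} is the same for $\beta$ and $\tilde\beta$. By Theorem \ref{T4} and Proposition \ref{rigid}, $V(s,\cdot)$ has the same limit $U^*|_{\Sp^n_+}$ as $s\to+\infty$ and as $s\to-\infty$. The estimates in (R1) allow us to pass to the limit in $E$, so $E(+\infty)=E(-\infty)$. Since $\beta\ne a$, the formula for $E'$ gives $V_s\equiv0$. Hence $U=U^*$.

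(2) By Proposition \ref{known}(1), $U(X)\to\infty$ as $X\to0$. By Corollary \ref{sym}(1), $u=u_\psi$ for a positive solution $\psi$ of \eqref{ode} with $|\psi'|\le a\psi$. Lemma \ref{apriori} shows that $\psi$ and $\psi'$ are bounded. By Proposition \ref{known}(1) and (R2), there are $s_k\to+\infty$ such that $T_{s_k}\psi$ converges in $C^2_{loc}$ to a function $\phi$ lying between positive constants. By dominated convergence, $\phi\in\cM$ and $\cH(\psi)=\cH(\phi)$. This number is negative by Theorem \ref{T3}, so Lemma \ref{apriori} gives $\inf\psi>0$. Thus $\psi\in\cM$, and $u$ is a Fowler solution by Theorem \ref{T3}. \hfill$\square$

\end{document}
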